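\documentclass[11pt,reqno,a4paper]{amsart}
\usepackage[british]{babel}
\usepackage{amsmath,amssymb,enumerate,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\ii}{\mathbf{i}}
\newcommand{\tv}{\mathbf{t}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\fl}[1]{\lfloor #1\rfloor}

\begin{document}
\title[The dimension gap and the rank]{The dimension gap of self-affine sets and the rank of the Lyapunov spectrum}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We ask when the Hausdorff dimension of a self-affine set in $\R^d$ is the supremum of the dimensions of its ergodic measures. For commuting linear parts the answer is governed by the rank of the matrix of Lyapunov exponents. In rank one the variational principle holds with arbitrary overlaps; this covers every self-affine set whose maps have a common linear part. In rank two it holds if the projections are weakly separated, and it can fail otherwise. In rank at least three it can fail with all coordinates separated, whatever linear relations are imposed on the exponents. We also construct an irreducible, strongly separated system with a dimension gap.
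\end{abstract}

\maketitle

\section{Introduction and Statements}

Let $A_1,\dots,A_N$ be invertible $d\times d$ matrices of norm less than one, and consider the iterated function system (IFS) $\Phi=\{f_i(x)=A_ix+\tv_i\}_{i=1}^N$. For a word $w=i_1\dots i_n$ of length $|w|=n$ put $f_w=f_{i_1}\circ\cdots\circ f_{i_n}$ and $A_w=A_{i_1}\cdots A_{i_n}$. The \emph{self-affine set} $\Lambda$ of $\Phi$ is the image of $\Sigma^+=\{1,\dots,N\}^{\mathbb N}$ under the natural projection $\pi(\ii)=\lim_n f_{i_1\dots i_n}(0)$. The \emph{strong separation condition} (SSC) asks that the sets $f_i(\Lambda)$ be pairwise disjoint.

We write $\dim_H$ for Hausdorff dimension and refer to \cite{Fb} for its basic properties. The \emph{dynamical dimension} of $\Phi$ is
\[
\dim_D\Phi=\sup\{\dim_H\pi_*\mu:\ \mu\text{ is an ergodic shift-invariant measure on }\Sigma^+\}.
\]
If $\mu$ is ergodic and $\dim_H\pi_*\mu=\dim_H\Lambda$, we call $\pi_*\mu$ a \emph{dimension maximizing measure}. We say that the \emph{variational principle} holds if $\dim_D\Phi=\dim_H\Lambda$, and that $\Phi$ has a \emph{dimension gap} otherwise.

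For generic systems there is no gap. K\"aenm\"aki \cite{K}, building on Falconer \cite{F}, found dimension maximizing measures for almost all translations when the norms are small. B\'ar\'any and Rams \cite{BR} found them for almost all matrices in a class of strongly separated planar systems. B\'ar\'any, Hochman and Rapaport \cite{BHR} replaced genericity in the plane by strong irreducibility. Recently Li, Pan and Zhang \cite{LPZ}, using a theorem of Morris and Sert \cite{MS}, treated separated systems with Zariski dense linear parts in every dimension. Rapaport \cite{R} treated diagonal systems whose coordinates have distinct contraction ratios and no exact overlaps. In these results the dimension is the one predicted by Falconer's singular value function.

The situation is different when that prediction fails. Dimension maximizing measures exist for the carpets of Bedford \cite{Be}, McMullen \cite{Mc}, Lalley and Gatzouras \cite{LG} and Bara\'nski \cite{Bar}. They also exist for the sponges of Kenyon and Peres \cite{KP}, and for the weakly separated systems with a common linear part studied by Feng and Hu \cite{FH}. On the other hand, Das and Simmons \cite{DS} constructed a diagonal system in $\R^3$ with a dimension gap; see \cite{BB} for a random version of their theory. Overlaps cause further irregularity. Banaji \cite{Ban} recently gave a self-affine set in $\R^3$, with a common diagonal linear part, whose box dimension does not exist.

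We identify the feature of the linear parts that decides whether a gap can occur when they commute. In that case they can be put in triangular form simultaneously over $\mathbb C$, with diagonal entries $\lambda_1(i),\dots,\lambda_d(i)$. The \emph{exponent vector} of $A_i$ is
\[
(-\log|\lambda_1(i)|,\dots,-\log|\lambda_d(i)|)\in(0,\infty)^d,
\]
and the \emph{rank} of $\Phi$ is the dimension of the linear span of the exponent vectors. It does not depend on the translations, and it is at most the number of distinct linear parts.

Let $\chi_1,\dots,\chi_m$ be the distinct functions among $i\mapsto-\log|\lambda_j(i)|$, and let $\R^d=V_1\oplus\dots\oplus V_m$ be the corresponding invariant decomposition (Lemma~\ref{ldec}). Extend $\chi=(\chi_1,\dots,\chi_m)$ additively to words. For $J\subseteq\{1,\dots,m\}$ let $P_J$ be the projection onto $V_J=\bigoplus_{j\in J}V_j$ along the other summands. For $\beta\in[0,\infty)^m$ and $L>0$ put
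\[
J(\beta,L)=\{j:\beta_j\leq L\}.
\]
A non-empty set of the form $J(\chi(w),L)$ is called \emph{principal}. The next condition is a version of the asymptotically weak separation condition of \cite{FH}.

\begin{definition}\label{dws}
The IFS $\Phi$ has \emph{weakly separated projections} if the following holds for every principal $J$, every $\varepsilon>0$ and all large $n$. For every matrix $B$, each unit cube of $V_J$ contains at most $e^{\varepsilon n}$ distinct points $P_JB^{-1}f_w(0)$ with $|w|=n$ and $A_w=B$.
\end{definition}

This holds, with arbitrary exact overlaps, if the $A_i^{-1}$ are diagonal integer matrices and the translations are rational, since then $A_w^{-1}f_w(0)$ lies in a fixed lattice. It also holds for the \emph{good sponges} of \cite{DS}. These are the diagonal systems mapping $[0,1]^d$ into itself such that, whenever $p$ is a probability vector and $J=J(\sum_ip_i\chi(i),L)\ne\emptyset$, the distinct maps among the $P_Jf_i$ send the open unit cube to disjoint sets.

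\begin{theorem}\label{tmain}
Let $\Phi$ be an affine IFS on $\R^d$ with commuting linear parts. Suppose that either
\begin{enumerate}[(i)]
\item $\Phi$ has rank one, or
\item $\Phi$ has rank two and weakly separated projections.
\end{enumerate}
Then $\dim_H\Lambda=\dim_D\Phi$.
\end{theorem}

Part (i) has no separation or arithmetic hypothesis. It applies to every IFS $\{Ax+\tv_i\}_{i=1}^N$, for any invertible contraction $A$, and in particular to the set of \cite{Ban}. Part (ii) allows any ambient dimension and any number of distinct Lyapunov exponents. The next theorem shows that the hypotheses are sharp.

\begin{theorem}\label{tgap}
\begin{enumerate}[(i)]
\item Let $E\subseteq\R^d$ be a linear subspace that meets $(0,\infty)^d$, with $\dim E\geq3$. There is a good sponge satisfying the SSC, with three linear parts and exponent vectors in $E$, which has a dimension gap.
\item There is a diagonal IFS on $\R^6$ satisfying the SSC, with only two linear parts, which has a dimension gap.
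\item There is an affine IFS on $\R^7$ satisfying the SSC, whose linear parts have no common non-trivial invariant subspace, which has a dimension gap.
\end{enumerate}
\end{theorem}

\begin{cor}\label{cgood}
Let $E\subseteq\R^d$ be a linear subspace that meets $(0,\infty)^d$. Every good sponge with exponent vectors in $E$ carries a dimension maximizing measure if and only if $\dim E\leq2$. In that case the measure can be taken to be self-affine.
\end{cor}

Let us explain the role of the rank. Averaging over scales bounds $\dim_H\Lambda$ by the value of a control problem. The state is the direction of the accumulated exponent vector, so in rank $r$ the state space has dimension $r-1$. In rank one the state cannot move. In rank two it moves on an interval, where every one-form is exact, and so a cycle gains nothing over a steady state. In rank three a cycle can gain an amount proportional to the area it encloses. In Theorem~\ref{tgap}(ii), overlapping coordinates supply the missing degree of freedom.

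Averaging over scales goes back to \cite{Mc,KP}. The preference of one-dimensional control problems for steady states is a familiar principle in optimization; compare \cite{H}. The use of exponentially periodic cycles to produce a gap is due to Das and Simmons \cite{DS}. Overlaps that carry information to finer scales also drive the example of \cite{Ban}.

We do not treat general non-commuting reducible systems, and so we do not settle whether a gap can occur in the plane. Apart from Corollary~\ref{cgood}, we do not claim that the supremum defining $\dim_D\Phi$ is attained. The dimensions $6$ and $7$ in Theorem~\ref{tgap} have not been optimized.

\subsection*{Structure of the paper}
Section~\ref{sp} gives a lower bound for the dynamical dimension in terms of entropies at a finite scale. The two parts of Theorem~\ref{tmain} are proved in Sections~\ref{sone} and~\ref{stwo}. The last section contains the proofs of Theorem~\ref{tgap} and Corollary~\ref{cgood}.

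\section{Preliminaries}\label{sp}

In Sections~\ref{sp}--\ref{stwo} the matrices $A_i$ commute. Unless stated otherwise, $C$ denotes a constant that depends only on $\Phi$ and may change from line to line. Put $\chi_{\min}=\min_{i,j}\chi_j(i)>0$.

\begin{lemma}\label{ldec}
There is a decomposition $\R^d=V_1\oplus\dots\oplus V_m$, invariant under all $A_i$, such that for every non-empty word $w$ and every $j$
\begin{equation}\label{edist}
\|A_w|_{V_j}\|\leq C|w|^de^{-\chi_j(w)}\quad\text{and}\quad\|A_w^{-1}|_{V_j}\|\leq C|w|^de^{\chi_j(w)}.
\end{equation}
\end{lemma}

\begin{proof}
The space $\mathbb C^d$ is the direct sum of the joint generalized eigenspaces. On each of them $A_i=\lambda(i)\exp(N_i)$, with commuting nilpotent $N_i$. Hence $A_w^{\pm1}$ is the scalar $\prod_k\lambda(i_k)^{\pm1}$ times the exponential of a nilpotent matrix of norm at most $C|w|$. The sum of the spaces with $-\log|\lambda(\cdot)|=\chi_j$ is invariant under complex conjugation. Let $V_j$ be its real part.
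\end{proof}

Fix a basis of each $V_j$. We write $x_j$ for the component of $x$ in $V_j$, and $\fl x$ for the vector of integer parts of the coordinates of $x$. Let $H$ denote Shannon entropy. Suppose that $U,U'$ are bounded random vectors with $\|U'-QU-a\|\leq R$, where the linear map $Q$ and the vector $a$ are not random. Counting the possible values of $\fl{U'}$ gives
\begin{equation}\label{ecomp}
H(\fl{U'}\mid\fl U)\leq C+d\log(1+\|Q\|+R).
\end{equation}

A probability distribution $\theta$ on words is \emph{homogeneous} if each letter occurs the same number of times in all the words of its support. These words then have a common length, a common linear part $B$ and a common vector $\chi(\theta):=\chi(w)$. For a random word $w$ with law $\theta$ put
\[
H_J(\theta)=H\bigl(\fl{P_JB^{-1}f_w(0)}\bigr),\qquad \mathbf H(\theta)=(H_J(\theta))_{J\subseteq\{1,\dots,m\}}.
\]

For $\beta\in(0,\infty)^m$ and a real vector $h=(h_J)_J$ with $h_\emptyset=0$, define
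\begin{equation}\label{eD}
\D(\beta,h)=\int_0^\infty h_{J(\beta,L)}\frac{dL}{L^2}=\int_0^\infty h_{J(\beta,1/u)}\,du.
\end{equation}
This is the Ledrappier--Young expression in the form used in \cite{DS}. It is continuous, linear in $h$, and homogeneous of degree $-1$ in $\beta$. Let $\one$ be the vector with $\one_J=1$ for $J\neq\emptyset$ and $\one_\emptyset=0$. Then $\D(\beta,\one)=1/\min_j\beta_j$.

We use one deep result. Feng \cite{Fe} proved that the natural projection of any ergodic measure under a contracting affine IFS is exact dimensional. Consequently (see \cite{Y}), if the law of a random point $X$ is a self-affine measure, then its Hausdorff dimension equals $\lim_{L\to\infty}H(\fl{e^LX})/L$.

\begin{lemma}\label{llow}
There is a constant $C_0=C_0(\Phi)$ such that $\D(\beta,h)\leq\dim_D\Phi$ whenever $(\beta,h)$ is a convex combination of pairs $(\chi(\theta),\mathbf H(\theta)-C_0\one)$ with $\theta$ homogeneous.
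\end{lemma}

\begin{proof}
By continuity and homogeneity it is enough to treat
\[
(\beta,h)=\sum_{k=1}^p(\chi(\theta_k),\mathbf H(\theta_k)-C_0\one),
\]
where repetitions are allowed. Extend the sequence $(\theta_k)$ with period $p$. Let $w_1,w_2,\dots$ be independent words with laws $\theta_1,\theta_2,\dots$, and put $X=\pi(w_1w_2\dots)$.

The law $\nu$ of $X$ is a self-affine measure for a subsystem of an iterate of $\Phi$. Averaging the shifts of the law of $w_1w_2\dots$ over one period gives an ergodic measure. Its projection is a finite convex combination of images of $\nu$ under invertible affine maps. Thus $\dim_H\nu\leq\dim_D\Phi$.

The matrices $B_k=A_{w_1\dots w_k}$ are not random. For large $L$ put
\[
k_j=p\fl{L/\beta_j},\qquad K=\max_jk_j,\qquad Q_k=\bigl(\fl{B_{\min\{k,k_j\}}^{-1}X_j}\bigr)_{j=1}^m.
\]
Fix $1\leq k\leq K$, and write $J_k=\{j:k_j\geq k\}$ and $W=(w_1,\dots,w_{k-1})$. Products of the $A_i$ are uniformly bounded, so \eqref{ecomp} gives $H(Q_{k-1}\mid Q_k)\leq C$. Also $X\in f_{w_1\dots w_{k-1}}(0)+B_{k-1}\Lambda$, so $H(Q_{k-1}\mid W)\leq C$. Finally,
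\[
B_k^{-1}X\in B_k^{-1}f_{w_1\dots w_{k-1}}(0)+A_{w_k}^{-1}f_{w_k}(0)+\Lambda.
\]
Since $w_k$ is independent of $W$, this gives $H(Q_k\mid W)\geq H_{J_k}(\theta_k)-C$. Therefore
\begin{align*}
H(Q_k)-H(Q_{k-1})&=H(Q_k\mid Q_{k-1})-H(Q_{k-1}\mid Q_k)\\
&\geq H(Q_k\mid W)-H(Q_{k-1}\mid W)-C\geq H_{J_k}(\theta_k)-C_0,
\end{align*}
where $C_0$ depends only on $\Phi$.

During the $a$-th period we have $J_k=J(\beta,L/a)$. Summing over $k$ yields
\[
H(Q_K)\geq\sum_{a\geq1}h_{J(\beta,L/a)}=L\,\D(\beta,h)+O(1).
\]
By \eqref{edist} and \eqref{ecomp}, $H(Q_K)\leq H(\fl{e^LX})+O(\log L)$. Dividing by $L$ gives $\dim_H\nu\geq\D(\beta,h)$.
\end{proof}

In the next two sections we may assume that $\dim_H\Lambda>0$, and we fix $0<s<\dim_H\Lambda$. By Frostman's lemma, $\Lambda$ carries a probability measure that gives mass $O(r^s)$ to balls of radius $r$. Lifting it to $\Sigma^+$, we obtain a random sequence $\ii$ such that $X=\pi(\ii)$ satisfies
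\begin{equation}\label{efrost}
H(\fl{e^LX})\geq sL-O(1)\qquad\text{for all }L\geq0.
\end{equation}
The law of $\ii$ need not be invariant. Our task is to show that $s\leq\dim_D\Phi$.

\section{The variational principle in rank one}\label{sone}

\begin{proof}[Proof of Theorem~\ref{tmain}(i)]
After relabelling, $\chi_j=c_j\chi_1$ with $1=c_1<\dots<c_m$. Put $c_{m+1}=\infty$ and $\gamma_j=1/c_j-1/c_{j+1}$. For $t\geq0$ define
\[
Y_j(t)=\bigl(\fl{e^{c_lt}X_l}\bigr)_{l\leq j},\qquad R_j(t)=H(Y_j(t)),\qquad G(t)=\sum_{j=1}^m\gamma_jR_j(t).
\]
Note that $0\leq R_j(t)\leq C(1+t)$.

We first find a good scale. Let $t_j=L/c_j$. The variables $Y_1(t_1),\dots,Y_m(t_m)$ determine $\fl{e^LX}$, and $Y_{j+1}(t_{j+1})$ determines $Y_j(t_{j+1})$. Moreover, $H(Y_j(t_{j+1})\mid Y_j(t_j))\leq C$ by \eqref{ecomp}. The chain rule gives
\begin{align*}
H(\fl{e^LX})&\leq R_m(t_m)+\sum_{j<m}H\bigl(Y_j(t_j)\mid Y_j(t_{j+1})\bigr)\\
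&\leq R_m(L/c_m)+\sum_{j<m}\bigl(R_j(L/c_j)-R_j(L/c_{j+1})\bigr)+C.
\end{align*}
Combine this with \eqref{efrost}, divide by $L^2$ and integrate over $[1,T]$. For each fixed $c\geq1$,
\[
\int_1^TR_j(L/c)\frac{dL}{L^2}=\frac1c\int_1^TR_j(t)\frac{dt}{t^2}+O(1).
\]
Hence $s\log T\leq\int_1^TG(t)t^{-2}\,dt+O(1)$, and so
\begin{equation}\label{egood}
\limsup_{t\to\infty}G(t)/t\geq s.
\end{equation}

Now fix a large $t$, and let $w$ be the shortest prefix of $\ii$ with $\chi_1(w)\geq t$. Then $\chi_1(w)=t+O(1)$. The vector $\mathbf c$ that counts the letters of $w$ takes $O(t^N)$ values, and the conditional law $\theta_{\mathbf c}$ of $w$ given $\mathbf c$ is homogeneous. We have $X\in A_w(A_w^{-1}f_w(0)+\Lambda)$, and $\|e^{c_lt}A_w|_{V_l}\|\leq Ct^d$ by \eqref{edist}. Applying \eqref{ecomp} conditionally on $\mathbf c$, we get
\[
R_j(t)\leq H(\mathbf c)+H(Y_j(t)\mid\mathbf c)\leq\E\,H_{\{1,\dots,j\}}(\theta_{\mathbf c})+O(\log t).
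\]
So some $\theta=\theta_{\mathbf c}$ satisfies $\sum_j\gamma_jH_{\{1,\dots,j\}}(\theta)\geq G(t)-O(\log t)$. By Lemma~\ref{llow} and \eqref{eD},
\[
\dim_D\Phi\geq\frac1{\chi_1(\theta)}\sum_{j=1}^m\gamma_j\bigl(H_{\{1,\dots,j\}}(\theta)-C_0\bigr)\geq\frac{G(t)-O(\log t)}{t+O(1)}.
\]
Together with \eqref{egood} this gives $\dim_D\Phi\geq s$.
\end{proof}

\section{The variational principle in rank two}\label{stwo}

The following proposition is the only place where the rank is used in this section. Superscripts index the terms of a sequence.

\begin{prop}\label{pcontrol}
Let $\mathcal Y$ be a compact convex set of pairs $(\beta,h)$ in the domain of $\D$, whose first components lie in a two-dimensional linear subspace $E$. Suppose that $\D\leq D$ on $\mathcal Y$, where $D\geq0$, and let $\varepsilon>0$. Then there is $C'=C'(\mathcal Y,D,\varepsilon)$ such that every sequence $(\beta^k,h^k)\in\mathcal Y$, with partial sums $S^k=\beta^1+\dots+\beta^k$, satisfies
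\[
\sum_{k=2}^K\D(S^{k-1},h^k)\leq(D+\varepsilon)\log K+C'\qquad\text{for all }K\geq2.
\]
\end{prop}

\begin{proof}
Put $a(\beta)=\beta_1$, and choose a linear form $b$ such that $(a,b)$ are coordinates on $E$. The values of $b/a$ on $\mathcal Y$ form a compact interval $I$. For $\kappa\in I$ let $g(\kappa)\in E$ be the vector with $a=1$ and $b=\kappa$; its entries are positive. Define two linear functions on $\mathcal Y$ by
\[
v_\kappa=b(\beta)-\kappa a(\beta),\qquad r_\kappa=\D(g(\kappa),h)-(D+\varepsilon)a(\beta).
\]
If $v_\kappa=0$, then $\beta=a(\beta)g(\kappa)$, so $r_\kappa=a(\beta)(\D(\beta,h)-D-\varepsilon)<0$. Thus the image of $\mathcal Y$ under $(v_\kappa,r_\kappa)$ is a compact convex set that misses the half-line $\{0\}\times[0,\infty)$.

Separating the two sets gives $p\in\R$ and $q\geq0$ with $pv_\kappa+qr_\kappa<0$ on $\mathcal Y$. By compactness we may increase $q$ slightly, so that $q>0$. Hence $r_\kappa<\psi v_\kappa$ on $\mathcal Y$, with $\psi=-p/q$. The same number $\psi$ works for all nearby $\kappa$, and for fixed $\kappa$ the admissible $\psi$ form a convex set. A partition of unity therefore gives a Lipschitz function $\psi:I\to\R$ with
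\begin{equation}\label{edual}
\D(g(\kappa),h)\leq(D+\varepsilon)a(\beta)+\psi(\kappa)\bigl(b(\beta)-\kappa a(\beta)\bigr)
\end{equation}
for all $\kappa\in I$ and $(\beta,h)\in\mathcal Y$. Let $\Psi$ be a primitive of $\psi$.

Put $t_k=a(S^k)$ and $\kappa_k=b(S^k)/t_k$. Then $t_k$ is comparable to $k$, and $\kappa_k\in I$ by convexity. Moreover, $S^k=t_kg(\kappa_k)$ and
\[
\kappa_k-\kappa_{k-1}=\frac{b(\beta^k)-\kappa_{k-1}a(\beta^k)}{t_k}=O(1/k).
\]
Apply \eqref{edual} with $\kappa=\kappa_{k-1}$ and divide by $t_{k-1}$. This gives
\[
\D(S^{k-1},h^k)\leq(D+\varepsilon)(\log t_k-\log t_{k-1})+\Psi(\kappa_k)-\Psi(\kappa_{k-1})+O(k^{-2}),
\]
with a constant independent of the sequence. The sum telescopes, and $\Psi$ is bounded.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{tmain}(ii)]
Fix $\varepsilon>0$. Choose $n$ so large that the bound of Definition~\ref{dws} holds for all principal sets, $N\log(n+1)\leq\varepsilon n$, and $C_0\leq\varepsilon n\chi_{\min}$. Constants in $O(\cdot)$ may now depend on $n$ and $\varepsilon$. If $J$ is principal and $w$ has a homogeneous law $\theta$ on words of length $n$, then Definition~\ref{dws} gives
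\begin{equation}\label{eexact}
H(P_Jf_w(0))\leq H_J(\theta)+\varepsilon n.
\end{equation}

Cut the random sequence of \eqref{efrost} into words of length $n$, writing $\ii=w_1w_2\dots$. Let $\mathbf c_k$ count the letters of $w_k$, so that $H(\mathbf c_k)\leq\varepsilon n$. Let $\theta_k$ be the conditional law of $w_k$ given $\mathbf c_1,\dots,\mathbf c_k$. It is a random homogeneous distribution. The vector $S^k=\chi(w_1\dots w_k)$ and the matrix $B_k=A_{w_1\dots w_k}$ are functions of $\mathbf c_1,\dots,\mathbf c_k$. We set $S^0=0$ and $B_0=\mathrm{Id}$.

For $L\geq1$ put $K(L)=\fl{L/(n\chi_{\min})}+1$ and
\[
Z_k=P_{J(S^{k-1},L)}f_{w_k}(0).
\]
The set $J(S^{k-1},L)$ is principal or empty, and it is empty for $k>K(L)$. We have $X=\sum_{k\geq1}B_{k-1}f_{w_k}(0)$. If $k_j$ is the first index with $S^{k_j}_j>L$, then the $j$-th component of $X-\sum_kB_{k-1}Z_k$ lies in $B_{k_j}P_{\{j\}}\Lambda$. By \eqref{edist} its norm is $O(L^de^{-L})$. So, given $\mathbf c_k$ and $Z_k$ for all $k\leq K(L)$, the variable $\fl{e^LX}$ has entropy $O(1+\log L)$. Using \eqref{efrost}, the chain rule and \eqref{eexact}, we obtain
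\begin{align*}
sL&\leq\sum_{k\leq K(L)}\bigl(H(\mathbf c_k)+H(Z_k\mid\mathbf c_1,\dots,\mathbf c_k)\bigr)+O(1+\log L)\\
&\leq\frac{2\varepsilon L}{\chi_{\min}}+\E\sum_{k\geq1}H_{J(S^{k-1},L)}(\theta_k)+O(1+\log L).
\end{align*}
Divide by $L^2$ and integrate over $[1,T]$. The term $k=1$ contributes $O(1)$, and the terms with $k>K(T)$ vanish. The integrands are non-negative, so \eqref{eD} gives
\begin{equation}\label{eavg}
\Bigl(s-\frac{2\varepsilon}{\chi_{\min}}\Bigr)\log T\leq\E\sum_{k=2}^{K(T)}\D(S^{k-1},\mathbf H(\theta_k))+O(1).
\end{equation}

Let $\mathcal Y$ be the closed convex hull of the pairs $(\chi(\theta),\mathbf H(\theta)-C_0\one)$, where $\theta$ runs over the homogeneous distributions on words of length $n$. This set is compact, and its first components lie in a plane because the rank is two. By Lemma~\ref{llow} and continuity, $\D\leq\dim_D\Phi$ on $\mathcal Y$. Also $\D(S^{k-1},C_0\one)\leq\varepsilon/(k-1)$ by the choice of $n$.

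By Proposition~\ref{pcontrol}, the sum in \eqref{eavg} is therefore at most $(\dim_D\Phi+2\varepsilon)\log T+O(1)$, uniformly over all realizations. Letting $T\to\infty$ and then $\varepsilon\to0$ gives $s\leq\dim_D\Phi$.
\end{proof}

\section{Proof of Theorem~\ref{tgap}}

All three examples come from one construction. In this section $j$ runs over the coordinates $1,\dots,d$.

Let $\Delta$ be a convex polytope with vertex set $\T$. We call its vertices \emph{types}. Let $\chi_j>0$ and $e_j\geq0$ be affine functions on $\Delta$, and put $u_j=e_j/\chi_j$. Fix a large $M$. For each type $\tau$ choose digit sets $D_j(\tau)\subset[0,1]$ with $\fl{e^{Me_j(\tau)}}$ elements. Let $\Phi$ consist of the maps
\[
(\xi_j)_{j=1}^d\mapsto\bigl(e^{-M\chi_j(\tau)}\xi_j+a_j\bigr)_{j=1}^d,\qquad\tau\in\T,\quad a_j\in D_j(\tau).
\]

The coordinate $j$ is \emph{thin} if $u_j<1$ on $\Delta$. For thin $j$ and large $M$ we can, and always do, choose the digits so that the intervals $a+[0,e^{-M\chi_j(\tau)}]$, with $\tau\in\T$ and $a\in D_j(\tau)$, are pairwise disjoint subsets of $[0,1]$. If a sequence of types $(\tau_k)$ is fixed, the points of $\Lambda$ with a coding of these types form a product $K_1\times\dots\times K_d$.

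\begin{lemma}\label{lmodel}
There is a constant $C_1$, independent of $M$ and of the digits, with the following properties.
\begin{enumerate}[(a)]
\item $\dim_D\Phi\leq\max_{z\in\Delta}\sum_j\min\{1,u_j(z)\}+C_1/M$.
\item Let $z:[1,\infty)\to\Delta$ be smooth, with $(tz(t))'\in\Delta$ for all $t$. For large $L$ define $t_j(L)$ by $t_j\chi_j(z(t_j))=L$. Then there is a sequence of types with $\sum_{k\leq n}\tau_k=nz(n)+o(n)$, and for this sequence
\[
\dim_H\prod_{j\text{ thin}}K_j\geq\liminf_{L\to\infty}\sum_{j\text{ thin}}u_j\bigl(z(t_j(L))\bigr)-C_1/M.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\chi_*$ be the smallest value of the $\chi_j$ on $\Delta$.

(a) For an ergodic measure, the average of the first $n$ types converges almost surely to some $z\in\Delta$. By Egorov's theorem it suffices to bound the box dimension of the projection of a set on which the convergence is uniform. We cover this projection at scale $e^{-ML}$.

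Fix the types of the first $\lceil L/\chi_*\rceil$ letters; there are $|\T|^{\lceil L/\chi_*\rceil}$ choices. The $j$-th coordinate is then determined at this scale by the $j$-th digits of the first $L/\chi_j(z)+o(L)$ letters. These digits can be chosen in at most $\exp(MLu_j(z)+o(L))$ ways. The coordinate also lies in a bounded interval, which is covered by $O(e^{ML})$ intervals of length $e^{-ML}$. Multiplying the bounds proves (a).

(b) The derivative of $t\chi_j(z(t))$ is $\chi_j((tz(t))')\geq\chi_*$, so $t_j(L)$ is well defined. By convexity, $(k+1)z(k+1)-kz(k)\in\Delta$. Choose the $\tau_k$ independently at random with these means. By the strong law of large numbers, almost every choice has the required partial sums.

Let $j$ be thin, and give $K_j$ the measure for which the digits are independent and uniform. The construction intervals of level $n$ are disjoint and have equal length. Let $n$ be the last level at which this length is at least $e^{-ML}$, so that $n=t_j(L)+o(L)$. An interval of length $e^{-ML}$ meets at most three intervals of level $n$. Its mass is therefore at most
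\[
3\cdot2^n\exp\Bigl(-M\sum_{k\leq n}e_j(\tau_k)\Bigr)\leq2^{L/\chi_*}\exp\bigl(-MLu_j(z(t_j(L)))+o(L)\bigr).
\]
Apply the mass distribution principle to the product measure.
\end{proof}

We take $C_1\geq(\log|\T|)/\chi_*$, as in the proof.

\begin{proof}[Proof of Theorem~\ref{tgap}(i)]
After relabelling, the first three coordinates are linearly independent on $E$. The projection of $E\cap(0,\infty)^d$ to these coordinates is then a non-empty open set. So for a sufficiently large $\omega>1$ there is $c\in E\cap(0,\infty)^d$ with
\[
\omega\log c_j\in2\pi\Z\qquad(j=1,2,3).
\]
Choose an affine map $(\chi_1,\dots,\chi_d):\R^2\to E$, equal to $c$ at the origin, such that
\[
\chi_1(x,y)=c_1(1+x),\qquad\chi_2(x,y)=c_2(1+y),\qquad\chi_3(x,y)=c_3.
\]
Let $\Delta\subset[-\frac1{10},\frac1{10}]^2$ be a triangle with the origin in its interior, so small that all $\chi_j$ are positive on it. Put $e_j=0$ for $j>3$, and define the affine functions $e_1,e_2,e_3$ by
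\[
u_1=\frac12+\frac{x+y}{1+x},\qquad u_2=\frac12+\frac{y-x}{1+y},\qquad u_3=\frac12-2y.
\]
All coordinates are thin. Hence $\Phi$ is a good sponge satisfying the SSC, with three linear parts and exponent vectors in $E$. On $\Delta$,
\begin{equation}\label{esteady}
u_1+u_2+u_3=\frac32-\frac{x^2}{1+x}-\frac{y^2}{1+y}-\frac{xy(y-x)}{(1+x)(1+y)}\leq\frac32,
\end{equation}
because the last fraction has modulus at most $(x^2+y^2)/8$. By Lemma~\ref{lmodel}(a), $\dim_D\Phi\leq\frac32+C_1/M$.

Now let $\zeta(\varphi)=\rho(\cos\varphi,-\sin\varphi)$ and $z(t)=\zeta(\omega\log t)$. For small $\rho>0$, both $z$ and $(tz)'=\zeta+\omega\zeta'$ stay in $\Delta$. Given $L$, put $\varphi=\omega\log L$ and $(x,y)=\zeta(\varphi)$, so that $\zeta'(\varphi)=(y,-x)$. By the choice of $c$, modulo $2\pi$ we have
\[
\omega\log t_1=\varphi-\omega x+O(\rho^2),\qquad\omega\log t_2=\varphi-\omega y+O(\rho^2),\qquad\omega\log t_3=\varphi.
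\]
Here $\omega$ is fixed and the errors are uniform in $L$. It follows that $z(t_3)=(x,y)$ and
\begin{align*}
z(t_1)&=(x-\omega xy,\ y+\omega x^2)+O(\rho^3),\\
z(t_2)&=(x-\omega y^2,\ y+\omega xy)+O(\rho^3).
\end{align*}
Using \eqref{esteady} and $x^2+y^2=\rho^2$, we get
\begin{align*}
\sum_{j=1}^3u_j(z(t_j))&=\frac32-\rho^2+\omega(x^2-xy)+\omega(xy+y^2)+O(\rho^3)\\
&=\frac32+(\omega-1)\rho^2+O(\rho^3).
\end{align*}
Choose $\rho$ small and then $M$ large. Lemma~\ref{lmodel}(b) gives
\begin{equation}\label{egap}
\dim_H\Lambda>\frac32+\frac{3C_1}M,
\end{equation}
so $\Phi$ has a dimension gap.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{tgap}(ii)]
We first work in $\R^5$. Let $\Delta=[-\frac1{10},\frac1{10}]^3$, with coordinates $(x,y,v)$, and let $\omega=10$. Put
\[
\chi_1=1+x,\qquad\chi_2=\chi_4=\chi_5=1,\qquad\chi_3=e^{\pi/(2\omega)}.
\]
There are two linear parts, according to the sign of $x$ at the vertex. Define the $e_j$ by
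\[
u_1=\frac12+\frac y{1+x},\quad u_2=\frac12-y+v,\quad u_3=\frac12-v,\quad u_4=1+x,\quad u_5=1+y.
\]
The first three coordinates are thin and the last two are not. On $\Delta$,
\[
\sum_{j=1}^5\min\{1,u_j\}=\frac72-\frac{xy}{1+x}+\min\{0,x\}+\min\{0,y\}\leq\frac72.
\]
Indeed, if $xy<0$, then $|xy|/(1+x)\leq\frac19\min\{|x|,|y|\}$. Thus $\dim_D\Phi\leq\frac72+C_1/M$ for every choice of the digits.

Consider the curve $z(t)=\zeta(\omega\log t)$, where
\[
\zeta(\varphi)=\bigl(\rho(2+\cos\varphi),\ \rho(2-\sin\varphi),\ \rho^2W(\varphi)\bigr)
\]
and $W$ is a trigonometric polynomial chosen below. For small $\rho$ this curve satisfies the assumptions of Lemma~\ref{lmodel}(b). With $\varphi=\omega\log L$ and $(x,y,v)=\zeta(\varphi)$, we have
\[
\omega\log t_1=\varphi-\omega x+O(\rho^2),\qquad\omega\log t_2=\varphi,\qquad\omega\log t_3=\varphi-\pi/2.
\]
Hence $u_1(z(t_1))=\frac12+y-xy+\omega\rho x\cos\varphi+O(\rho^3)$, and
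\[
\sum_{j=1}^3u_j(z(t_j))=\frac32+\rho^2\bigl(F(\varphi)+W(\varphi)-W(\varphi-\pi/2)\bigr)+O(\rho^3),
\]
where $F(\varphi)=(2+\cos\varphi)(\omega\cos\varphi-2+\sin\varphi)$.

The trigonometric polynomial $F$ has degree two and mean $\omega/2-4=1$. Since $e^{-ik\pi/2}\neq1$ for $k=\pm1,\pm2$, we can choose $W$ so that the bracket is identically $1$. For small $\rho$, Lemma~\ref{lmodel}(b) then gives a sequence of types with
\[
\dim_H(K_1\times K_2\times K_3)\geq\frac32+\frac{\rho^2}2-\frac{C_1}M.
\]

We next show that $\dim_HK_4=\dim_HK_5=1$ for suitable digits, by the transversality argument of \cite{F}. Along our curve $x\geq\rho$. So if $M\geq2$ and $M\rho>\log2$, then
\[
\prod_{k\leq n}|D_4(\tau_k)|\geq2^{-n}e^{Mn(1+\rho)-o(n)}\geq e^{Mn}\qquad\text{for all large }n.
\]
Choose all the digits of the fourth coordinate independently and uniformly in $[0,1]$. Let $\xi,\xi'\in K_4$ have codings of types $(\tau_k)$ that first differ at position $n+1$. The derivative of $\xi-\xi'$ with respect to the $(n+1)$-st digit of $\xi$ has modulus at least
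\[
e^{-Mn}\Bigl(1-\sum_{k\geq1}e^{-Mk}\Bigr)\geq\tfrac12e^{-Mn}.
\]
Therefore $\E|\xi-\xi'|^{-\sigma}=O(e^{Mn\sigma})$ for each $0<\sigma<1$. Two independent uniform codings agree in the first $n$ positions with probability $O(e^{-Mn})$. So the expected $\sigma$-energy of the uniform measure on $K_4$ is finite, and $\dim_HK_4=1$ almost surely. The same argument applies to $K_5$, since $y\geq\rho$.

Hausdorff dimension is superadditive under products. Hence $\dim_H\Lambda\geq\frac72+\rho^2/2-C_1/M$, which gives a gap for large $M$.

Finally, we obtain the SSC by a standard lifting, also used in \cite{Ban}. Number the maps $1,\dots,N$, and let the $i$-th map act on a sixth coordinate by $\xi\mapsto\delta\xi+(i-1)/N$, where $0<\delta<1/N$. The new system satisfies the SSC and still has two linear parts. Its Hausdorff dimension is no smaller, and its dynamical dimension is larger by at most $\log N/\log(1/\delta)$. The gap persists for small $\delta$.
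\end{proof}

\begin{proof}[Proof of Theorem~\ref{tgap}(iii)]
Let $\Phi=\{f_i\}_{i=1}^N$ be the system of part (i) for $E=\R^3$, so that \eqref{esteady} and \eqref{egap} hold. Index the coordinates of $\R^7$ by $\Z/7\Z$ and put $P=\{0,1,3\}$. Two distinct translates of $P$ have at most one common point.

Let $\delta<1/2$ be smaller than all the contraction ratios of $\Phi$. Let $F_i$ act as $f_i$ on the coordinates in $P$, and as multiplication by $\delta$ on the others. Let
\[
F_0(\xi)=\delta S\xi+(1-\delta)(1,\dots,1),
\]
where $S$ sends the $j$-th basis vector to the $(j+1)$-st. The maps of $\Phi'=\{F_0,\dots,F_N\}$ send the unit cube to disjoint subsets of itself, so $\Phi'$ satisfies the SSC. Its attractor contains a copy of $\Lambda$.

The algebra generated by the linear parts contains $S$ and all conjugates of the linear part of $F_1$ by powers of $S$. These diagonal matrices distinguish any two coordinates. So the algebra contains all diagonal matrices, and hence all matrices. Thus $\Phi'$ is irreducible. By \eqref{egap}, it remains to prove that $\dim_D\Phi'\leq\frac32+3C_1/M$ for small $\delta$.

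Let $\mu$ be ergodic. For a sequence $\ii$, let $k_n\in\Z/7\Z$ be the number of zeros among its first $n$ letters. Apply the ergodic theorem to the resulting $\Z/7\Z$-extension of $\mu$, which has at most seven ergodic components. It shows that the pairs $(k_n,i_{n+1})$ almost surely have limiting frequencies, and that the frequency vector takes finitely many values. As in Lemma~\ref{lmodel}(a), we restrict to a set on which the frequencies converge uniformly to one such vector. We bound the box dimension of its projection by covering at scale $e^{-L}$.

Let $q_k$ be the frequency of the steps with $k_n=k$ and $i_{n+1}\neq0$. Such a step acts through $\Phi$ on the coordinates in $P+k$, and contracts the other coordinates by $\delta$. A step with $i_{n+1}=0$ contracts every coordinate by $\delta$.

Fix $0<\eta<1/4$, and call the coordinate $j$ \emph{slow} if $\sum_{k\in j-P}q_k>1-\eta$. All the other coordinates are determined at scale $e^{-L}$ by the first $L/(\eta\log(1/\delta))+o(L)$ letters. Together they contribute at most
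\[
\varepsilon_\delta=\frac{\log(N+1)}{\eta\log(1/\delta)}
\]
to the dimension. If there is at most one slow coordinate, the dimension is thus at most $1+\varepsilon_\delta$.

Suppose that there are two slow coordinates. By the intersection property of $P$, some $k$ has $q_k>1-2\eta$, and all slow coordinates lie in $P+k$. Call the steps counted by $q_k$ \emph{regular}. The average type of the regular letters converges to some $z\in\Delta$.

Among the first $\lceil L/(M\chi_*)\rceil$ letters, specify the positions and values of the irregular letters and the types of the regular ones. There are at most
\[
\exp\bigl((C_1/M+\varepsilon'_\eta)L+o(L)\bigr)
\]
choices, where $\varepsilon'_\eta$ does not depend on $\delta$ and tends to $0$ with $\eta$. Every step contracts each coordinate by at least $e^{-M\chi_*}$, so later letters are irrelevant at this scale.

Given these data, the coordinate of $P+k$ that corresponds to the $l$-th coordinate of $\Phi$ depends only on the $l$-th digits of the regular letters. It is determined at scale $e^{-L}$ by the first $L/(M\chi_l(z))+o(L)$ of these digits, since irregular letters only add contraction. This leaves at most $\exp(Lu_l(z)+o(L))$ possibilities. By \eqref{esteady}, the dimension is at most
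\[
\frac32+\frac{C_1}M+\varepsilon'_\eta+\varepsilon_\delta.
\]
Choosing first $\eta$ and then $\delta$ small completes the proof.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cgood}]
If $\dim E\geq3$, apply Theorem~\ref{tgap}(i). Suppose that $\dim E\leq2$, and let $\Phi$ be a good sponge with exponent vectors in $E$. For principal $J$, the distinct maps $P_Jf_w$ with $|w|=n$ send the open unit cube to disjoint sets. If they share the linear part $B$, then the points $P_JB^{-1}f_w(0)$ are $1$-separated in the maximum norm. So $\Phi$ has weakly separated projections, and $\dim_H\Lambda=\dim_D\Phi$ by Theorem~\ref{tmain}.

Das and Simmons \cite{DS} proved two facts about good sponges. First, $\dim_D\Phi$ is the supremum of the dimensions of the self-affine measures of $\Phi$. Second, the self-affine measure with weights $p$ has dimension $\D(\sum_ip_i\chi(i),h(p))$, where $h_J(p)$ is the entropy of the image of $p$ under $i\mapsto P_Jf_i$. This expression is continuous on the simplex of probability vectors, so the supremum is attained.
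\end{proof}

\end{document}
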